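\documentclass[leqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\bp}{\mathbf p}
\newcommand{\ba}{\mathbf a}
\newcommand{\be}{\mathbf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\ob}{\mathrm{ob}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\vol}{\mathrm{vol}}
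\newcommand{\Sym}{\mathrm{Sym}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Deformation theory of associative submanifolds\\ near branched multiple covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Associative submanifolds can collapse onto a multiple cover of another associative.
The rescaled limit is a Fueter section of the bundle of hyperk\"ahler quotients of the $(1,k)$ ADHM Seiberg--Witten equation, that is, a $k$--valued harmonic spinor.
We construct smooth Kuranishi models around every such section whose graph is smooth, nowhere vertical and finite over the base, with no restriction on the branching.
This includes all non-degenerate harmonic $\Z_2$ spinors.
The models contain every nearby associative integral current.
It follows that, in a generic family of coclosed $G_2$--structures, each non-degenerate harmonic $\Z_2$ spinor creates or destroys exactly one embedded associative.
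Every branched double cover of every associative is born in this way in an open set of families.
\end{abstract}

\section{Introduction}

Donaldson and Segal \cite{DS} and Joyce \cite{Joy} proposed to obtain invariants of $G_2$--manifolds by counting instantons and associative submanifolds.
The number of associatives changes when the $G_2$--structure is deformed.
One therefore has to find the transitions which occur in $1$--parameter families, and weights which cancel them.
One expected transition is the collapse of an associative onto a $k$--fold cover of another associative $P$.
It should be governed by Fueter sections of $\Sym^kN$, where $N$ is the normal bundle of $P$.
Since $\Sym^k\mathbf H$ is the hyperk\"ahler quotient of the $(1,k)$ ADHM representation, the same sections should appear at infinity in a Seiberg--Witten moduli space.
This coincidence is the basis of Doan and Walpuski's proposal to weight $kP$ by a count of ADHM monopoles \cite[Sections 4--6]{DW19}.

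The deformation theory at infinity of Seiberg--Witten moduli spaces was developed in \cite{DW20} for Fueter sections which avoid the singular locus of the quotient; see \cite{Wal} for the corresponding gluing theorem for $G_2$--instantons.
A section of $\Sym^kN$ which avoids the singular locus is an unbranched cover, and can be deformed to an associative using the implicit function theorem.
Branched sections are much harder to deal with.
With the branch locus held fixed, the Dirac operator has an infinite-dimensional cokernel, and moving the branch locus loses derivatives \cite{Tak,Don,Par23}.
They cannot be ignored, because they too appear in codimension one \cite{DW21,Par23}.

This article treats the branched case.
Theorem~\ref{Thm_Kuranishi} constructs Kuranishi models for the moduli space of associatives around branched Fueter sections, and proves that they contain all nearby associative currents, smooth or not.
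Theorem~\ref{Thm_WallCrossing} describes the resulting wall-crossing.
These two statements are modelled on the main results of \cite{DW20}.
Theorem~\ref{Thm_Z2} shows that for harmonic $\Z_2$ spinors the wall-crossing has its simplest form generically, and that it does occur, for every branched double cover.

The closest earlier results are the following.
Takahashi \cite{Tak} and Parker \cite{Par23} developed the deformation theory of non-degenerate harmonic $\Z_2$ spinors.
The case $\eps=0$ of Theorem~\ref{Thm_Kuranishi} extends the local description they obtain to any number of sheets and to more general branching, by a different method.
He \cite{He} deformed non-degenerate harmonic $\Z_2$ $1$--forms to special Lagrangians, and Parker \cite{Par24} deformed harmonic $\Z_2$ spinors to solutions of the Seiberg--Witten equation with two spinors.
For the Fueter equation as an adiabatic limit of the associative equation see also \cite{KP}.
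To our knowledge, neither the existence nor the uniqueness of associatives near a branched Fueter section was known.

Our method is to work on the graph of the Fueter section, which is a closed manifold, and to forget the branch locus.
On the graph the linearized equation has smooth coefficients, but it is not elliptic.
We prove a compactness estimate for it in the sense of Kohn and Nirenberg \cite{KN}, and use the associative equation as an elliptic regularization.
The estimate is the second variation of a calibration identity.
The identity itself holds for currents and gives the uniqueness statement, by a blow-up argument in the manner of Allard \cite{All} and Simon \cite{Sim}.
We do not treat Fueter sections with singular graph, and we do not prove that the wall-crossing found here is cancelled by that of ADHM monopoles.

\section{Main results}

\subsection{The blown-up associative equation}

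A $G_2$--structure on an oriented $7$--manifold $Y$ is a $3$--form $\phi$ which is pointwise equivalent to $dt\wedge\omega+\Re\Omega$ on $\R\times\C^3$.
It determines a metric, a cross product, and a $4$--form $\psi=*\phi$; conversely, $\psi$ determines $\phi$.
It is \textbf{coclosed} if $d\psi=0$.
Torsion-free $G_2$--structures are coclosed.
An oriented $3$--plane is \textbf{associative} if $\phi$ restricts to its volume form.
An \textbf{associative cycle} is a compactly supported integral $3$--current without boundary almost all of whose tangent planes are associative.

\begin{definition}
A $3$--plane $\Xi$ is \textbf{critical} for a $4$--form $\psi$ if $\iota_w\psi|_\Xi=0$ for every vector $w$.
A submanifold is critical if all of its tangent planes are.
\end{definition}

For a $G_2$--structure, a plane is critical if and only if it is associative for one of its orientations \cite{HL}.

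Fix a closed, connected associative $P$ for some coclosed $G_2$--structure.
Denote its normal bundle by $\pi\colon N\to P$, and identify a neighborhood of the zero section with a neighborhood of $P$ in $Y$.
Denote multiplication by $\eps$ on $N$ by $s_\eps$.

\begin{definition}
The \textbf{parameter space} $\cP$ is the space of coclosed $G_2$--structures for which $P$ is associative, with the $C^\infty$ topology.
For $\bp\in\cP$ with $4$--form $\psi_\bp$ set
\[
  \psi_{\bp,\eps}:=\eps^{-2}s_\eps^*\psi_\bp .
\]
\end{definition}

Since $P$ is critical, $s_\eps^*\psi_\bp$ is divisible by $\eps^2$.
Hence $\psi_{\bp,\eps}$ extends smoothly to $\eps=0$.
For $\eps>0$, a submanifold $\Gamma\subset N$ is critical for $\psi_{\bp,\eps}$ if and only if $\eps\Gamma$ is critical for $\psi_\bp$.
For $\eps=0$, a section $\Psi$ of $N$, and a vertical vector field $w$, we have
\[
  \Psi^*(\iota_w\psi_{\bp,0})=\langle D_\bp\Psi,w\rangle\,\vol_P .
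\]
Here $D_\bp$ is the self-adjoint operator of Dirac type which controls the deformations of $P$ \cite{McL}.
We call $P$ \textbf{unobstructed} if $D_\bp$ is invertible.
In this case $P$ persists under small deformations of the $G_2$--structure, so every nearby family of coclosed $G_2$--structures can be moved into $\cP$ by diffeomorphisms.

\subsection{Fueter submanifolds}

\begin{definition}
A \textbf{Fueter submanifold} with respect to $\bp$ is a closed, embedded $3$--manifold $\Gamma\subset N$ which is critical for $\psi_{\bp,0}$, and such that $\pi|_\Gamma$ has finite fibers and nowhere vanishing derivative.
Its \textbf{ramification locus} $R$ is the set of points at which $\pi|_\Gamma$ is not a local diffeomorphism.
\end{definition}

By Proposition~\ref{Prop_R}, $R$ is nowhere dense and $\Gamma$ can be oriented so that $\pi$ preserves the orientation away from $R$.
If $\pi|_\Gamma$ has degree $k$, then $\Gamma$ is the graph of a $k$--valued harmonic spinor.
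The ramification may be of any order, and $R$ need not be a submanifold.

\begin{definition}
\label{Def_Z2}
A \textbf{non-degenerate harmonic $\Z_2$ spinor} consists of a non-empty link $Z\subset P$, a Euclidean line bundle $\mathfrak l\to P\setminus Z$ with monodromy $-1$ around every meridian, and a nowhere vanishing section $\Psi$ of $N\otimes\mathfrak l$ with $D_\bp\Psi=0$.
We require that $\Psi=\Psi_0+\Psi_1$ near $Z$, where, with $r$ denoting the distance to $Z$:
\begin{enumerate}
\item $\Psi_0$ is homogeneous of degree $1/2$ in the normal directions, varies smoothly along $Z$, and is non-zero on every normal disc, and
\item for some $\delta>0$, $\Psi_1$ and all its iterated derivatives by vector fields tangent to $Z$ are $O(r^{1+\delta})$.
\end{enumerate}
\end{definition}

This is the usual notion.
A harmonic $\Z_2$ spinor in the sense of Taubes \cite{Tau} whose zero set is a link has such an expansion \cite{Maz,Par23}, and the only condition is the non-vanishing of $\Psi_0$.

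\begin{prop}
\label{Prop_Z2Graph}
The closure of the graph of $\pm\Psi$ is a Fueter submanifold.
It is diffeomorphic to the double cover of $P$ branched along $Z$ which is determined by $\mathfrak l$.
\end{prop}

The proof is deferred to Appendix~\ref{Sec_Graph}.

Let $\Gamma$ be a Fueter submanifold with respect to $\bp_0$.
Choose a metric on the manifold $N$ which is invariant under $-1$, and use it to identify a neighborhood of $\Gamma$ with a disc bundle in its normal bundle $N\Gamma$.
Given a $4$--form $\psi$ and a small section $u$ of $N\Gamma$, define a section $\cF_\psi(u)$ of $N\Gamma$ by
\begin{equation}
\label{Eq_F}
  \langle\cF_\psi(u),w\rangle\,\vol_\Gamma=u^*(\iota_w\psi).
\end{equation}
The graph of $u$ is critical if and only if $\cF_\psi(u)=0$.
If $\psi$ is closed, then $\cF_\psi$ is the gradient of the integral of $\psi$ over a cobordism from $\Gamma$ to the graph of $u$.
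Therefore, the linearization $L_0$ of $\cF_{\psi_{\bp_0,0}}$ at $u=0$ is formally self-adjoint.
It is elliptic only away from $R$.
Set
\[
  K:=\ker\big(L_0\colon C^\infty(N\Gamma)\to C^\infty(N\Gamma)\big).
\]
Dilations preserve Fueter submanifolds, so $K$ contains the normal component $\hat v$ of the radial vector field of $N$.
Unless $\Gamma=P$, we have $\hat v\neq0$.

\subsection{Kuranishi models}

We call a map defined on a subset of $\cP$ smooth if it is smooth on every finite-dimensional smooth family of parameters, and its derivatives depend continuously on the family.

\begin{theorem}
\label{Thm_Kuranishi}
Let $\Gamma$ be a Fueter submanifold with respect to $\bp_0\in\cP$.
Then $K$ is finite-dimensional.
There are a vector space $O$ with $\dim O=\dim K$, neighborhoods $\cU$ of $\bp_0\in\cP$ and $\cI$ of $0\in O$, a constant $\eps_0>0$, a smooth map
\[
  \ob\colon\cU\times[0,\eps_0)\times\cI\to O,
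\]
and a smooth family of submanifolds $\Gamma(\bp,\eps,\kappa)\subset N$ over the same domain with $\Gamma(\bp_0,0,0)=\Gamma$, such that the following hold for all $\bp\in\cU$ and $\eps\in[0,\eps_0)$:
\begin{enumerate}
\item $\Gamma(\bp,\eps,\kappa)$ is critical for $\psi_{\bp,\eps}$ if and only if $\ob(\bp,\eps,\kappa)=0$.
For $\eps>0$ this means that $\eps\,\Gamma(\bp,\eps,\kappa)$ is an embedded associative.
\item Every critical submanifold for $\psi_{\bp,\eps}$ in a fixed $C^\infty$ neighborhood of $\Gamma$ is equal to $\Gamma(\bp,\eps,\kappa)$ for a unique $\kappa$.
\item There is a tubular neighborhood $\cV$ of $\Gamma$, independent of $\bp$ and $\eps$, with the following property.
If $\eps>0$, then every associative cycle for $\bp$ which is supported in $\eps\cV$ and homologous to $\eps\Gamma$ in $\eps\cV$ is equal to $\eps\,\Gamma(\bp,\eps,\kappa)$ for a unique $\kappa$.
\end{enumerate}
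\end{theorem}

\begin{remark}
Near a simple ramification point, $\eps\Gamma$ has curvature of order $\eps^{-2}$, whereas $\eps\cV$ has a fixed width in the directions of $P$.
Thus (3) is not a consequence of Allard's theorem.
In particular, it asserts that no singularities and no additional topology can form near the branch locus.
\end{remark}

\subsection{Wall-crossing}

Let $(\bp_\lambda)$ be a smooth path in $\cP$, and let $\Gamma\neq P$ be a Fueter submanifold with respect to $\bp_0$.
We call $\Gamma$ a \textbf{transverse crossing} if
\[
  K=\R\hat v\quad\text{and}\quad
  \frac{d}{d\lambda}\Big|_{\lambda=0}\int_\Gamma\iota_{\hat v}\psi_{\bp_\lambda,0}\neq0 .
\]

\begin{theorem}
\label{Thm_WallCrossing}
If $\Gamma$ is a transverse crossing, then there are a smooth function $\lambda(\eps)$ and a smooth family of submanifolds $\Gamma_\eps$, for $\eps\in[0,\eps_0)$, with $\lambda(0)=0$ and $\Gamma_0=\Gamma$, such that:
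\begin{enumerate}
\item For $\eps>0$, $\tilde P_\eps:=\eps\Gamma_\eps$ is an embedded associative for $\bp_{\lambda(\eps)}$.
It is unobstructed if and only if $\lambda'(\eps)\neq0$.
\item There is a tubular neighborhood $\cV$ of $\Gamma$ such that, for small $|\lambda|$ and $\eps>0$, every associative cycle for $\bp_\lambda$ supported in $\eps\cV$ and homologous to $\eps\Gamma$ in $\eps\cV$ is equal to some $\tilde P_{\eps'}$ with $\lambda(\eps')=\lambda$.
\item If $\Gamma=-\Gamma$, then $\lambda'(0)=0$.
\end{enumerate}
\end{theorem}

We call a transverse crossing \textbf{simple} if $\Gamma=-\Gamma$ and $\lambda''(0)\neq0$.
Among the cycles described in (2) there is then exactly one associative on one side of $\lambda=0$, and none on the other.
It is embedded, unobstructed, and diffeomorphic to $\Gamma$, and it converges to a multiple of $P$ at the rate $|\lambda|^{1/2}$.
The same definitions apply at any point of a path.

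\begin{theorem}
\label{Thm_Z2}
~
\begin{enumerate}
\item For a residual subset of the paths in $\cP$ along which $P$ is unobstructed, the graph of every non-degenerate harmonic $\Z_2$ spinor is a simple crossing.
\item Let $\bp\in\cP$, and let $\tilde P\to P$ be a double cover branched along a non-empty link.
There is a path in $\cP$ along which $P$ is unobstructed and which has a simple crossing diffeomorphic to $\tilde P$.
Its $4$--forms can be chosen to be cohomologous to $\psi_\bp$, arbitrarily $C^0$--close to $\psi_\bp$, and equal to $\psi_\bp$ outside a small neighborhood of $P$.
Every $C^\infty$--close path of coclosed $G_2$--structures also has such a crossing.
\end{enumerate}
\end{theorem}

\begin{remark}
A $G_2$--structure is tamed if some closed $3$--form is positive on all associative planes \cite{DS,Joy}.
This condition is $C^0$--open, so the path in (2) is tamed if $\bp$ is.
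If $P$ is a $3$--sphere, then $\tilde P$ can be the double cover branched along any knot, for example a lens space or the Poincar\'e sphere.
These are rational homology spheres, and thus contribute to the count proposed in \cite{Joy}.
\end{remark}

\section{The equation near the ramification locus}

From now until the end of Section~\ref{Sec_Currents} we fix $\bp_0$, $\Gamma$, and a compact neighborhood $W$ of $\Gamma$ in $N$.

\subsection{Adiabatic structures}

Denote the coordinate $1$--forms on $\R^7=(\R\oplus\C)\oplus\C^2$ by $\tau,\eta_0,\eta_1,\eta_2$.
Set $\omega_j:=\frac i2\eta_j\wedge\bar\eta_j$ and $\Omega:=\eta_0\wedge\eta_1\wedge\eta_2$.
For $\eps\geq0$ define
\begin{equation}
\label{Eq_Model}
\begin{split}
  g&=\tau^2+|\eta_0|^2+\eps^2(|\eta_1|^2+|\eta_2|^2),\\
  \phi&=\tau\wedge(\omega_0+\eps^2\omega_1+\eps^2\omega_2)+\eps^2\Re\Omega,\\
  \psi&=\omega_0\wedge(\omega_1+\omega_2)+\eps^2\omega_1\wedge\omega_2-\tau\wedge\Im\Omega .
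\end{split}
\end{equation}
For $\eps>0$, $\phi$ is a $G_2$--structure with metric $g$ and $*\phi=\eps^2\psi$.
These tensors are invariant under the stabilizer $\mathrm{SO}(4)\subset G_2$ of the associative plane $\R\oplus\C$.
Hence they are defined on the fibers of $TP\oplus N$, which has an $\mathrm{SO}(4)$--structure induced by $\bp_0$.

\begin{definition}
Fix a large constant $\Lambda$.
An \textbf{adiabatic structure} is a pair $\ba=(\eps,\be)$ consisting of $\eps\in[0,1]$ and a smooth isomorphism $\be=(\theta,\vartheta)\colon TW\to\pi^*TP\oplus\pi^*N$ with
\[
  \|\theta|_{\ker d\pi}\|_{C^2}\leq\Lambda\eps .
\]
We denote the pullbacks of \eqref{Eq_Model} via $\be$ by $g$, $\phi$, and $\psi$ as well.
The form $\psi$ need not be closed.
\end{definition}

\begin{prop}
For $\bp$ near $\bp_0$ and small $\eps\geq0$ there is an adiabatic structure $\ba(\bp,\eps)$, depending smoothly on $(\bp,\eps)$, whose $4$--form is $\psi_{\bp,\eps}$.
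\end{prop}

\begin{proof}
The group $\mathrm{GL}^+(7)$ acts transitively on $G_2$--structures on $\R^7$, and on pairs consisting of a $G_2$--structure and an associative plane.
Using local sections of these actions, first along $P$ and then near $P$, we find an isomorphism $(\hat\theta,\hat\vartheta)$ which identifies $\bp$ with \eqref{Eq_Model} for $\eps=1$, satisfies $\hat\vartheta|_{TP}=0$, and depends smoothly on $\bp$.
Set $\theta:=s_\eps^*\hat\theta$ and $\vartheta:=\eps^{-1}s_\eps^*\hat\vartheta$.
Both extend smoothly to $\eps=0$, where $\theta$ is pulled back from $P$.
\end{proof}

Set $\ba_0=(0,\be_0):=\ba(\bp_0,0)$.

\begin{prop}
\label{Prop_Frame}
Let $\ba$ be close to $\ba_0$, and let $\nu$ be a vector field with $g(\nu,\nu)=1$ satisfying a fixed bound.
Locally, there is a coframe $\tau,\eta_0,\eta_1,\eta_2$ in which \eqref{Eq_Model} holds and
\[
  \tau(\nu)=1,\qquad \eta_0(\nu)=\eta_1(\nu)=\eta_2(\nu)=0 .
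\]
It is a smooth function of $\eps$, $\be$, and $\nu$.
The forms $\tau$ and $\eta_0$ are combinations of the components of $\theta$ and $\eps^2\vartheta$; in particular, their restrictions to the fibers of $\pi$ are $O(\eps)$ in $C^1$.
\end{prop}

\begin{proof}
Write $\mathfrak g_2=\mathfrak{so}(4)\oplus\mathfrak m$.
The elements of $\mathfrak m$ exchange $\R^3$ and $\R^4$, and evaluation on a unit vector of $\R^3$ maps $\mathfrak m$ onto $\R^4$.
If $X\in\mathfrak m$ has off-diagonal blocks $X'$ and $X''$, then the conjugate of $\eps X$ by $\mathrm{diag}(1,\eps)$ is
$\left(\begin{smallmatrix}0&\eps^2X'\\X''&0\end{smallmatrix}\right)$.
The exponential of this matrix preserves \eqref{Eq_Model}, is smooth in $\eps$, and has upper right block divisible by $\eps^2$.
For $\eps=0$ it is the shear by $X''$.
Such a shear and an element of $\mathrm{SO}(4)$ move $\nu$ to the first basis vector.
The implicit function theorem extends this to small $\eps$.
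\end{proof}

In such a coframe $\psi(w,\nu,X_1,X_2)=\Im\Omega(w,X_1,X_2)$.
Therefore, \emph{a plane $\Xi$ containing $\nu$ is critical if and only if $\Xi/\nu$ is a complex line in $\C^3$}.

\subsection{Ramified charts}

At a point of $R$ choose $\nu\in T\Gamma$ with $|d\pi(\nu)|=1$.
Since $d\pi$ is not injective on $T\Gamma$, the form $\eta_0$ vanishes on the complex line $T\Gamma/\nu$.
Hence the kernel of $d\pi|_{T\Gamma}$ is a $2$--plane.
Choose coordinates $(t,z)\in\R\times\R^2$ on $P$ with $dt(\nu)>0$, and coordinates $(\zeta,z')\in\R^2\times\R^2$ on the fibers of $N$ such that $d\zeta$ is injective on this $2$--plane.
Near the given point, $\Gamma$ and every $C^1$--close submanifold $\Gamma'$ are graphs
\[
  (z,z')=U(t,\zeta)=(U_z,U_{z'})
\]
over a small box $B$, the product of an interval and a disc, on which $\nabla_\zeta U_z$ is small.
We call this a \textbf{ramified chart}.
The \textbf{straightened coordinates} of $\Gamma'$ are $(t,\zeta,y)$ with $y:=(z,z')-U(t,\zeta)$.
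Denote by $\del_t=\del_0$, $\del_1$, $\del_2$ the coordinate vector fields of $t,\zeta^1,\zeta^2$ in these coordinates.

Suppose that $\Gamma'$ is critical in the chart, for an adiabatic structure close to $\ba_0$.
Apply Proposition~\ref{Prop_Frame} to the $g$--unit vector field $\nu$ in the direction of $\del_t$.
After an $\mathrm{SU}(2)$ rotation of $(\eta_1,\eta_2)$, there is a complex function $q(t,\zeta)$ such that
\[
  \mu_1:=\eta_0-q\eta_1\quad\text{and}\quad\mu_2:=\eta_2
\]
vanish on $T\Gamma'$.
We orient $\zeta$ so that $\omega_1(\del_1,\del_2)>0$, and set
\[
  \rho:=|q|+\eps,\qquad h:=\tau(\del_t)>0 .
\]
In what follows, constants are uniform for $\ba$ and $\Gamma'$ in a fixed $C^5$ neighborhood of $\ba_0$ and $\Gamma$.

The forms $\eta_0,\eta_1,\eta_2$ identify $\ker dt$ with $\C^3$, and $\eta_0$ is $O(\eps)$ on the $4$--plane $\ker d\pi\subset\ker dt$.
This $4$--plane is thus within $O(\eps)$ of $\ker\eta_0\cap\ker dt$, and
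\begin{equation}
\label{Eq_Vertical}
  |d\pi(X)|+|\tau(X)|\leq C\big(|\eta_0(X)|+\eps|X|\big)\quad\text{for }X\in\ker dt .
\end{equation}
In particular, along $\Gamma'$ we have
\begin{equation}
\label{Eq_rho}
  |\nabla_\zeta U_z|+|\tau(\del_1)|+|\tau(\del_2)|\leq C\rho .
\end{equation}

\begin{prop}
\label{Prop_R}
In a ramified chart of $\Gamma$ the following hold:
\begin{enumerate}
\item There are $m_*\in\mathbf N$ and $c>0$ with $\sum_{1\leq|\alpha|\leq m_*}|\del_\zeta^\alpha U_z|\geq c$ on $B$.
\item $R$ meets each slice $\{t=\mathrm{const}\}$ in a finite set, and is contained in a countable union of smooth curves.
\item The Jacobian of $\pi|_\Gamma$ does not change sign.
\end{enumerate}
\end{prop}

\begin{proof}
For $\ba_0$ we have $\pi^*\vol_P=\tau\wedge\omega_0$, which restricts to $|q|^2\tau\wedge\omega_1$ on $\Gamma$.
This proves (3).

On a slice, $\eta_0=E(\zeta)\,dU_z$ for a smooth family of real linear isomorphisms $E\colon\R^2\to\C$.
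This form is complex linear for the complex structure of $T\Gamma/\nu$.
In isothermal coordinates, $U_z$ therefore satisfies a Cauchy--Riemann equation for the complex structures $E^{-1}iE$.
By the Carleman similarity principle \cite[Theorem 2.3.5]{MS}, near each point $\zeta_0$ either $U_z$ is constant or
\[
  U_z(\zeta)-U_z(\zeta_0)=E(\zeta_0)^{-1}\big(a\,\ell(\zeta-\zeta_0)^m\big)+O(|\zeta-\zeta_0|^{m+1})
\]
with $a\in\C\setminus\{0\}$, $m\geq1$, and a real linear isomorphism $\ell\colon\R^2\to\C$.
The first case is excluded because $\pi|_\Gamma$ has finite fibers.
This gives (1), by compactness of the closed box, and the first part of (2).
The points of order $m\geq2$ lie in the zero set of $\del_1^{m-1}U_z$.
At each of them the $\zeta$--derivative of this function is invertible, so its zero set is a curve nearby.
\end{proof}

\section{A priori estimates}

Let $O\subset C^\infty(N\Gamma)$ be a finite-dimensional subspace, possibly zero, consisting of sections which vanish on a fixed neighborhood of $R$.
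Cover $R$ by finitely many ramified charts inside this neighborhood.
We consider smooth solutions $(u,o)\in C^\infty(N\Gamma)\times O$ of
\begin{equation}
\label{Eq_Extended}
  \cF_\psi(u)+o=0,
\end{equation}
where $\psi$ is the $4$--form of an adiabatic structure.
The graph $\Gamma'$ of $u$ is then critical in all the ramified charts.
Fix $m_0\geq\max\{m_*+4,10\}$ and a small $\delta_0>0$.
We call a solution \textbf{small} if
\[
  \eps+\|\be-\be_0\|_{C^{m_0}}+\|u\|_{H^{m_0}}+|o|\leq\delta_0 .
\]
Denote the linearization of $\cF_\psi$ at $u$ by $L$.

\begin{prop}
\label{Prop_APriori}
For every small solution, every $m\geq1$, and every $v\in C^\infty(N\Gamma)$ we have
\[
  \|u\|_{H^m}\leq C_m\quad\text{and}\quad
  \|v\|_{H^m}\leq C_m\big(\|Lv\|_{H^{m+1}}+\|v\|_{L^2}\big).
\]
The constant $C_m$ depends on $m$ and on bounds for finitely many derivatives of $\be$, but not on $\eps\geq0$.
\end{prop}

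The proof occupies this section.
Until its last part we work in one ramified chart, and $\|\cdot\|$ denotes the $L^2$ norm over $B$.

\subsection{The linearized equation}

In the chart we represent normal vector fields along $\Gamma'$ by maps $v\colon B\to\R^4$, tangent to the $y$--directions.
Set $v_j:=\mu_j(v)\in\C$, define $J$ by $(Jv)_j=iv_j$, and write $\dot v=\del_tv$.
Since $\Gamma'$ is critical, the linearized equation is intrinsically defined on its normal bundle, and we may compute it in straightened coordinates.
We continue to denote it by $L$, and write $\sigma^0,\sigma^1,\sigma^2$ for the coefficients of $\del_t,\del_1,\del_2$.
We regard these as bilinear forms.

The graph of $v$ is critical if and only if, for all $w$,
\[
  \psi(w,\del_t+\dot v,X_1,X_2)=h\Im\Omega(w,X_1,X_2)+\psi(w,\dot v,X_1,X_2)
\]
vanishes at the point $(t,\zeta,v)$, where $X_a:=\del_a+\del_av$.
Therefore,
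\begin{equation}
\label{Eq_L}
  \langle Lv,w\rangle=\sigma^0(\dot v,w)+\Im\mathcal Cv(w)
\end{equation}
with $\sigma^0(v,w)=\psi(w,v,\del_1,\del_2)$ and
\[
  \mathcal Cv(w):=\del_v(h\Omega)(w,\del_1,\del_2)+h\Omega(w,\del_1v,\del_2)+h\Omega(w,\del_1,\del_2v).
\]
The covector $h\Omega(\cdot,X_1,X_2)$ is a combination of $\eta_0,\eta_1,\eta_2$, annihilates $X_1$ and $X_2$, and vanishes for $v=0$.
Hence its linearization $\mathcal Cv$ is a combination of $\mu_1$ and $\mu_2$, and
\begin{equation}
\label{Eq_Conjugate}
  \Im\mathcal Cv(Jw)=\Re\mathcal Cv(w).
\end{equation}

Substitute $\eta_0=\mu_1+q\eta_1$ into \eqref{Eq_Model}, and use that $\mu_1,\mu_2$ annihilate $\del_1,\del_2$.
This gives
\begin{equation}
\label{Eq_sigma0}
  \sigma^0(v,w)=f\Im\big(\bar w_1v_1+(|q|^2+\eps^2)\bar w_2v_2\big)+\Im\big(b\,(w_1v_2-w_2v_1)\big).
\end{equation}
Here $f=\omega_1(\del_1,\del_2)$ is bounded below, and $b=\pm(\tau\wedge\eta_1)(\del_1,\del_2)$ is $O(\rho)$ by \eqref{Eq_rho}.
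Likewise, the principal part of $\mathcal C$ is $\pm h(w_1\mathcal Dv_2-w_2\mathcal Dv_1)$, where $\mathcal D=\eta_1(\del_2)\del_1-\eta_1(\del_1)\del_2$ is a Cauchy--Riemann operator.
In particular, $\sigma^1$ is invertible and $\Im\mathcal C$ is elliptic on each slice.

\begin{definition}
A family of bilinear forms $\fc$ on $\R^4$, parametrized by $B$ and bounded in $C^1$, is \textbf{admissible} if $|\fc(v,w)|\leq C\rho|v||w|$ whenever $v_1=w_1=0$.
\end{definition}

\begin{prop}
\label{Prop_Admissible}
Set $\beta:=h\Re\Omega$.
The forms $\sigma^0$, $\sigma^1$, $\sigma^2$, the first derivatives of $\sigma^0$, and $d\beta(\cdot,\cdot,\del_1,\del_2)$ are admissible.
\end{prop}

\begin{proof}
For $\sigma^0,\sigma^1,\sigma^2$ this is clear from the above formulae.
Differentiate \eqref{Eq_sigma0}, and recall that the maps $v\mapsto v_j$ also depend on the point.
Every resulting term contains one of the factors $v_1$, $w_1$, $b$, $q$, $\eps$, or their conjugates.

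Finally, let $v_1=w_1=0$.
Adding multiples of $\del_1$ and $\del_2$ to $v$ and $w$ does not change $d\beta(v,w,\del_1,\del_2)$, so we may assume that $\eta_1$, and thus $\eta_0$, vanishes on $v$ and $w$.
By \eqref{Eq_Vertical}, all four vectors are within $O(\rho)$ of $\ker d\pi$.
Since $\Omega$ contains the factor $\eta_0$, the restriction of $\beta$ to a fiber of $\pi$ is $O(\eps)$ in $C^1$.
Hence the restriction of $d\beta$ is $O(\eps)$.
\end{proof}

\subsection{The basic estimate}

Set
\[
  \cQ(v):=\|v\|^2+\|\nabla_\zeta v\|^2+\|\del_t(v_1)\|^2+\|\rho\,\dot v\|^2 .
\]
If $\fc$ is admissible and $\chi\in C_c^\infty(B)$, then for all $v$ and $v'$
\begin{equation}
\label{Eq_AdmissibleEstimate}
  \Big|\int\fc\big(v',J\del_t(\chi v)\big)\Big|
  \leq C\big(\|v'\|\,\cQ(\chi v)^{1/2}+\|v\|\,\cQ(\chi v')^{1/2}+\|v\|\|v'\|\big).
\end{equation}
To see this, split $v'$ into its components in $\ker\mu_1$ and $\ker\mu_2$.
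For the first component use the pointwise bound $|\fc(v',Jw)|\leq C|v'|(|w_1|+\rho|w|)$.
The second component is determined by $v'_1$, and for it we integrate by parts in $t$.

\begin{prop}
\label{Prop_Basic}
If $v$ has compact support in $B$, then
\[
  \cQ(v)\leq C\Big(\|v\|^2+\|Lv\|^2+\Big|\int\langle Lv,J\dot v\rangle\Big|\Big).
\]
\end{prop}

\begin{proof}
By \eqref{Eq_L}, \eqref{Eq_Conjugate}, and \eqref{Eq_sigma0},
\begin{equation}
\label{Eq_Multiplier}
  \langle Lv,J\dot v\rangle=\Re\mathcal Cv(\dot v)-f\big(|\mu_1(\dot v)|^2+(|q|^2+\eps^2)|\mu_2(\dot v)|^2\big).
\end{equation}
Write $\Re\mathcal Cv(w)=\mathfrak b^0(v,w)+\sum_{a=1}^2\mathfrak b^a(w,\del_av)$ with
\[
  \mathfrak b^0(v,w)=(\del_v\beta)(w,\del_1,\del_2),\qquad
  \mathfrak b^1=\beta(\cdot,\cdot,\del_2),\qquad
  \mathfrak b^2=-\beta(\cdot,\cdot,\del_1).
\]
The forms $\mathfrak b^1$ and $\mathfrak b^2$ are skew.
Integration by parts gives
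\begin{align*}
  2\int\mathfrak b^a(\dot v,\del_av)&=\int(\del_a\mathfrak b^a)(v,\dot v)-\dot{\mathfrak b}^a(v,\del_av),\\
  2\int\mathfrak b^0(v,\dot v)&=\int\mathfrak b^0(v,\dot v)-\mathfrak b^0(\dot v,v)-\dot{\mathfrak b}^0(v,v).
\end{align*}
The terms containing $\dot v$ add up to $d\beta(v,\dot v,\del_1,\del_2)$.
By Proposition~\ref{Prop_Admissible} and \eqref{Eq_AdmissibleEstimate}, it follows that
$|\int\Re\mathcal Cv(\dot v)|\leq C\|v\|\,\cQ(v)^{1/2}$.
Thus \eqref{Eq_Multiplier} gives
\[
  \|\mu_1(\dot v)\|^2+\|\rho\,\dot v\|^2\leq C\Big(\Big|\int\langle Lv,J\dot v\rangle\Big|+\|v\|\,\cQ(v)^{1/2}\Big).
\]
By \eqref{Eq_sigma0}, the left-hand side controls $\|\sigma^0\dot v\|^2$.
Since $\Im\mathcal C$ is elliptic on each slice,
$\|\nabla_\zeta v\|\leq C(\|Lv\|+\|\sigma^0\dot v\|+\|v\|)$.
The assertion follows by absorbing $\cQ(v)^{1/2}$.
\end{proof}

\begin{prop}
\label{Prop_Compact}
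For every $\delta>0$ there is a constant $C_\delta$ such that
$\|v\|\leq\delta\,\cQ(v)^{1/2}+C_\delta\|v\|_{H^{-1}}$
for all $v$ with compact support in $B$.
\end{prop}

\begin{proof}
Set $G:=\nabla_\zeta U_z$.
Let $t$ and the small solution vary.
The functions $G(t,\cdot)$ are bounded in $C^{m_*}$, and satisfy the lower bound of Proposition~\ref{Prop_R}(1) with $c/2$ instead of $c$.
Hence they form a precompact subset of $C^0$ all of whose limits are non-zero almost everywhere.
By Rellich's theorem and an argument by contradiction, on each slice
\[
  \|v\|\leq\delta\|\nabla_\zeta v\|+C_\delta\|G\otimes v\| ,
\]
and hence the same holds on $B$.
By \eqref{Eq_rho}, $\|G\otimes v\|_{H^1}\leq C\cQ(v)^{1/2}$.
Moreover, $\|G\otimes v\|_{H^{-1}}\leq C\|v\|_{H^{-1}}$.
Now interpolate.
\end{proof}

\subsection{Higher derivatives}

\begin{prop}
\label{Prop_Commuted}
Let $m\geq1$ and $\chi\in C^\infty_c(B)$.
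Given $v$, define for each multi-index $\alpha$ of length $m$
\[
  F_\alpha:=L\del^\alpha v+\sum_{j,l=0}^2\alpha_j(\del_j\sigma^l)\,\del_l\del^{\alpha-j}v ,
\]
where $\alpha-j$ is obtained by lowering $\alpha_j$ by one.
For every $\delta>0$,
\[
  \|\chi\nabla^mv\|\leq\delta\big(\|v\|_{H^m(B)}+\|F\|_{H^1(B)}\big)+C_{m,\delta}\|v\|_{H^{m-1}(B)} .
\]
\end{prop}

\begin{proof}
Set $\mathbf v:=\nabla^mv$, and apply Proposition~\ref{Prop_Basic} to $\chi\del^\alpha v$.
The section $L(\chi\del^\alpha v)$ has norm at most $C(\|\mathbf v\|+\|F\|)$.
It consists of three kinds of terms, which we pair with $J\del_t(\chi\del^\alpha v)$.

The terms $(\del_l\chi)\sigma^l\del^\alpha v$ and $\chi(\del_j\sigma^0)\del_t\del^{\alpha-j}v$ are admissible forms applied to components of $\mathbf v$.
For these we use \eqref{Eq_AdmissibleEstimate}.
For the terms $\chi(\del_j\sigma^a)\del_a\del^{\alpha-j}v$ with $a\in\{1,2\}$ we integrate by parts in $t$.
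This produces $\chi\del_a(\del_t\del^{\alpha-j}v)$, which is a component of $\chi\nabla_\zeta\mathbf v$.
In both cases the contribution is at most $C\|\mathbf v\|(\cQ(\chi\mathbf v)^{1/2}+\|\mathbf v\|)$.
For $\chi F_\alpha$ we also integrate by parts in $t$, and obtain the bound $C\|F\|_{H^1}\|\mathbf v\|$.

Summing over $\alpha$ yields $\cQ(\chi\mathbf v)\leq C_m(\|\mathbf v\|^2+\|F\|_{H^1}^2)$.
Since $\|\chi\mathbf v\|_{H^{-1}}\leq C\|v\|_{H^{m-1}}$, the assertion follows from Proposition~\ref{Prop_Compact}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_APriori}]
Choose a cut-off function in each ramified chart, such that the open sets on which they are equal to one cover $R$.
Away from a neighborhood of $R$, \eqref{Eq_Extended} is uniformly elliptic and the usual interior estimates apply.

We prove the first estimate by induction on $m>m_0$.
Suppose $u$ is bounded in $H^{m-1}$, and thus in $C^{m-3}$.
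The interior estimates bound $u$ in $H^m$ away from $R$.
In a ramified chart, apply $\del^\alpha$ to the first order equation satisfied by $U$.
The terms containing derivatives of $U$ of order $m$ and $m+1$ are exactly those in the definition of $F_\alpha$ for $v=U$.
Thus $F_\alpha$ and its first derivatives are sums of bounded functions times products $\prod_i\nabla^{k_i}U$ with $k_i\leq m$ and $\sum_i(k_i-1)\leq m+1$.
Since $m>7$, at most one $k_i$ exceeds $m-3$.
Hence $\|F\|_{H^1}\leq C(1+\|U\|_{H^m})$.
For the same reason, changing between $u$ and the local functions $U$ affects $H^m$ norms at most affinely.
Summing Proposition~\ref{Prop_Commuted} over the charts gives $\|u\|_{H^m}\leq C\delta\|u\|_{H^m}+C_\delta$, and we choose $\delta$ small.

The coefficients of $L$ are now bounded in every $C^m$.
For a normal vector field $v$, $F_\alpha-\del^\alpha Lv$ only involves derivatives of $v$ of order less than $m$.
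Thus $\|F\|_{H^1}\leq C(\|Lv\|_{H^{m+1}}+\|v\|_{H^m})$, and the same summation gives
$\|v\|_{H^m}\leq C(\|Lv\|_{H^{m+1}}+\|v\|_{H^{m-1}})$.
The second estimate follows by induction.
\end{proof}

\section{Construction of Kuranishi models}

Proposition~\ref{Prop_APriori} applied to $\ba_0$ and $u=0$ shows that $K$ is finite-dimensional.
Since $R$ is nowhere dense, there is a function $\chi\geq0$ on $\Gamma$, vanishing near $R$, with $\int\chi|v|^2>0$ for all non-zero $v\in K$.
Set $O:=\chi K$.
The $L^2$ pairing of $O$ with $K$ is non-degenerate.
Denote the $L^2$ projection onto $O$ by $\pr$.
We will solve
\begin{equation}
\label{Eq_Kuranishi}
  \cF_\psi(u)+o=0\quad\text{and}\quad\pr\,u=\kappa .
\end{equation}
The linearization of this system is
\[
  \bar L(v,o):=(Lv+o,\ \pr\,v).
\]
If $\eps>0$, then $L$ is elliptic at every small solution, because in the ramified charts it is the deformation operator of an associative.
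It has index zero since $\dim\Gamma$ is odd, and so does $\bar L$.

The operator $\bar L_0$ is formally self-adjoint.
It is injective on smooth sections: if $L_0v+o=0$, then $o\perp K$, so $o=0$ and $v\in K$; and if also $\pr\,v=0$, then $v=0$.

\begin{prop}
\label{Prop_Start}
For small $\eps\geq0$ there are adiabatic structures $\ba^\flat_\eps=(\eps,\be_\eps^\flat)$ for which $\Gamma$ is critical and which satisfy $\be^\flat_\eps=\be_0+O(\eps^2)$ in $C^\infty$.
\end{prop}

\begin{proof}
The $4$--form of $(\eps,\be_0)$ differs from $\psi_{\bp_0,0}$ by $O(\eps^2)$.
The four equations for a plane to be critical are transverse at $T\Gamma$, because the symbol of $L_0$ is invertible on some covector at every point.
Hence there is a smooth field of critical planes for $(\eps,\be_0)$ along $\Gamma$ which differs from $T\Gamma$ by $O(\eps^2)$.
Compose $\be_0$ with an automorphism $1+O(\eps^2)$ of $TW$ which maps $T\Gamma$ to this field.
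\end{proof}

\begin{prop}
\label{Prop_Invertible}
~
\begin{enumerate}
\item $\bar L_0$ is bijective on $C^\infty(N\Gamma)\oplus O$.
If $v\in L^2$ and $\bar L_0(v,o)=0$ in the sense of distributions, then $(v,o)=0$.
\item After decreasing $\delta_0$, there is a $C^\infty$ neighborhood of $\ba_0$ in which, for every small solution and every $m\geq1$,
\[
  \|v\|_{H^m}+|o|\leq C_m\|\bar L(v,o)\|_{H^{m+1}} .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Denote by $\bar L^\flat_\eps$ the operator for $\ba^\flat_\eps$ at $u=0$.
There are no sequences $\eps_n\to0$ and $(v_n,o_n)$ with $\|v_n\|_{L^2}+|o_n|=1$ and $\bar L^\flat_{\eps_n}(v_n,o_n)\to0$ in $C^\infty$.
Indeed, by Proposition~\ref{Prop_APriori} a subsequence would converge to a smooth non-zero element of $\ker\bar L_0$.
It follows that $\bar L^\flat_\eps$ is injective, hence bijective, for small $\eps>0$.
It also follows that, for a fixed smooth right-hand side, the solutions stay bounded in $L^2$ as $\eps\to0$.
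By Proposition~\ref{Prop_APriori} they stay bounded in $C^\infty$.
Passing to the limit shows that $\bar L_0$ is surjective.
A distributional element of the kernel is orthogonal to the image, and so vanishes.
This proves (1).

Suppose (2) fails for $m=1$.
Then there are solutions converging to $(\ba_0,0,0)$, and $(v_n,o_n)$ with $\|v_n\|_{L^2}+|o_n|=1$ and $\bar L(v_n,o_n)\to0$ in $H^2$.
By Proposition~\ref{Prop_APriori} a subsequence converges in $L^2$, and the limit contradicts (1).
The case $m>1$ follows from the case $m=1$ and Proposition~\ref{Prop_APriori}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_Kuranishi}(1) and (2)]
We proceed in three steps.

\medskip\noindent\textbf{Step 1.} \emph{Small solutions of \eqref{Eq_Kuranishi} are unique.}

If $(u,o)$ and $(u+v,o+o')$ are small solutions for the same $\ba$ and $\kappa$, then $\bar L(v,o')$ is quadratic in the $1$--jet of $v$.
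Therefore,
\[
  \|v\|_{H^1}+|o'|\leq C\|v\|_{H^3}^2\leq C\|v\|_{H^1}\|v\|_{H^5}.
\]
For small $\delta_0$ this forces $(v,o')=0$.

\medskip\noindent\textbf{Step 2.} \emph{Small solutions exist for $\eps>0$.}

Let $(\bp,\eps,\kappa)$ be close to $(\bp_0,0,0)$.
Join $(\ba^\flat_\eps,0)$ to $(\ba(\bp,\eps),\kappa)$ by a straight line, with $\eps$ held fixed.
This is a path of adiabatic structures.
At its initial point, $(u,o)=0$ is a solution.
Since $\bar L$ is elliptic and invertible at small solutions, the implicit function theorem continues the solution for as long as it stays small.
By Proposition~\ref{Prop_APriori} it then stays bounded in $C^\infty$.
By Proposition~\ref{Prop_Invertible}(2), its derivative along the path is bounded in $H^{m_0}\oplus O$ by
\[
  C\big(\|\be(\bp,\eps)-\be^\flat_\eps\|_{C^{m_0+1}}+|\kappa|\big).
\]
This is less than $\delta_0/2$ if $\cU$, $\eps_0$, and $\cI$ are small.
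Hence the solution stays small and reaches the end of the path.

\medskip\noindent\textbf{Step 3.} \emph{The solutions extend smoothly to $\eps=0$.}

For $\eps>0$ the solution depends smoothly on $(\bp,\eps,\kappa)$.
Each derivative with respect to these variables satisfies an equation of the form $\bar L(\cdot)=\text{terms involving derivatives of lower order}$.
By induction and Proposition~\ref{Prop_Invertible}(2), all these derivatives are bounded in $C^\infty$, uniformly in $\eps>0$.
Thus the solution extends smoothly to $\eps=0$.
The same bounds and uniqueness show that the derivatives depend continuously on the family of parameters.

\medskip
Define $\Gamma(\bp,\eps,\kappa)$ to be the graph of $u$, and set $\ob:=o$.
Then (1) is clear, and (2) follows from Step~1.
\end{proof}

We record two consequences of the construction.
At a zero of $\ob$, the map $\pr$ identifies $\ker L$ with $\ker\del_\kappa\ob$.
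Moreover, differentiating \eqref{Eq_Kuranishi} at $(\bp_0,0,0)$ in any direction and pairing with $v\in K$ gives
\begin{equation}
\label{Eq_dob}
  \langle\del\,\ob,v\rangle_{L^2}=-\int_\Gamma\iota_v\,\del\psi_{\bp,\eps}.
\end{equation}

\section{Associative currents near a Fueter submanifold}
\label{Sec_Currents}

In this section we prove Theorem~\ref{Thm_Kuranishi}(3).
We rescale all cycles by $\eps^{-1}$, so that they lie in $W$ and are associative for $\ba(\bp,\eps)$.
The mass measure $\|T\|$ is taken with respect to $g$.

\subsection{Away from the ramification locus}

\begin{prop}
\label{Prop_Allard}
Let $\bp_n\to\bp_0$ and $\eps_n\to0$, with $\eps_n>0$.
Let $T_n$ be associative cycles for $\ba(\bp_n,\eps_n)$ which are supported in, and homologous to $\Gamma$ in, tubular neighborhoods shrinking to $\Gamma$.
Over every compact subset of $\Gamma\setminus R$, $T_n$ is eventually the graph, with multiplicity one, of a section $\tilde u_n$ of $N\Gamma$, and $\tilde u_n\to0$ in $C^\infty$.
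\end{prop}

\begin{proof}
Undo the rescaling, and write $T=(s_{\eps_n})_*T_n$.
Since $T$ is calibrated by $\phi$, its first variation in the direction of a vector field $X$ is $T(\iota_Xd\phi)$.
Hence its mean curvature is uniformly bounded.
By the homotopy formula, $\phi=\pi^*\vol_P+d\gamma+\gamma'$ with $\gamma$ and $\gamma'$ vanishing along $P$.
As $T$ is supported within $O(\eps_n)$ of $P$, evaluating on $T$ shows that the mass of $T$ is bounded.

A point of $\Gamma\setminus R$ has a neighborhood in $N$ which is a disc bundle over a ball in $P$, and in which $\Gamma$ is the graph of a section.
For large $n$, the part $T'$ of $T$ corresponding to this neighborhood has no boundary over the open ball, and projects to it with degree one.
For a function $\chi$ with compact support in the ball,
\[
  \int\chi\,d\|T'\|=T'(\chi\phi)=\int_P\chi\,\vol_P+O(\eps_n).
\]
By Allard's theorem \cite{All}, over a smaller ball $T'$ is the graph of a section $\Psi_n$ which tends to zero in $C^{1,\alpha}$.
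It solves an elliptic system of which the zero section is a solution, so $\|\Psi_n\|_{C^m}\leq C_m\|\Psi_n\|_{C^0}\leq C_m\eps_n$ on smaller balls.
Thus $\Psi_n/\eps_n$ is bounded in $C^\infty$, and it converges uniformly to the sheet of $\Gamma$.
\end{proof}

\subsection{Near the ramification locus}

Let $\Gamma'$ be the graph of a small solution with $\eps>0$.
For an associative plane $\Xi$ with positive $g$--orthonormal basis $e_1,e_2,e_3$ set
\[
  \cA(\Xi):=|e_1|^2+|e_2|^2+|e_3|^2 ,
\]
where $|\cdot|$ is the norm of a fixed metric on $W$.
We evaluate $3$--forms on $\Xi$ by evaluating them on $e_1\wedge e_2\wedge e_3$.

We work in a ramified chart, with the straightened coordinates and coframe of $\Gamma'$, and set $\vol:=dt\wedge d\zeta^1\wedge d\zeta^2$.
We call a $3$--form \textbf{negligible} if it is bounded in $C^1$, vanishes on $T\Gamma'$, and has restriction $O(\eps)$ to the fibers of $\pi$.

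\begin{prop}
\label{Prop_Planes}
There is a measurable function $Q$ on the associative planes, with $0\leq Q\leq C\cA$, such that the following hold where $|y|$ is small:
\begin{enumerate}
\item $Q\leq C\Re\Omega(\Xi)+\sum_{j=1}^2 i\,(\tau\wedge\mu_j\wedge\bar\mu_j)(\Xi)$.
\item $|\Upsilon(\Xi)|\leq C(Q^{1/2}\cA^{1/2}+|y|\cA)$ for every negligible $\Upsilon$.
\item $|\vol(\Xi)|\leq C\cA$ and $\cA\leq C(\vol(\Xi)+Q)$.
\end{enumerate}
\end{prop}

\begin{proof}
We may take $|\cdot|^2=\tau^2+\sum|\eta_j|^2$.
Every $g$--unit vector then has norm at most $1/\eps$.
Choose $e_1$ in the direction of the projection of $\nu$ to $\Xi$, so that $e_2,e_3\perp\nu$.
With $J=\nu\times$, we can write
\[
  e_1=\cos\varphi\,\nu+\sin\varphi\,n,\qquad
  e_3=e_1\times e_2=\cos\varphi\,Je_2+\sin\varphi\,n\times e_2
\]
for some $\varphi\in[0,\pi/2]$ and a $g$--unit vector $n\perp\nu$.
Set
\[
  \varsigma:=\eps^{-1}\sin\varphi\quad\text{and}\quad
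  Q:=\varsigma^2+|\mu_1(e_2)|^2+|\mu_2(e_2)|^2 .
\]
If $\varphi\neq0$, then $e_2\perp e_1$ and $e_3\perp\nu$ imply that $n$ and $e_2$ are orthonormal for the Hermitian metric on $\nu^\perp$.
Hence $|\eta_0(n)|^2+|\eta_0(e_2)|^2\leq1$, so $|n|^2+|e_2|^2\geq\eps^{-2}$, and $\varsigma^2\leq\cA$.
It follows that $\cA$ is comparable to $|e_2|^2+\varsigma^2$, and that $Q\leq C\cA$.

Since $g(Je_2,n\times e_2)=g(\nu,n)=0$, the first summand of $\phi$ in \eqref{Eq_Model} takes the value $\cos^2\varphi$ on $\Xi$.
As $\phi(\Xi)=1$, we obtain the calibration identity
\[
  \Re\Omega(\Xi)=\varsigma^2 .
\]
If $\alpha$ is a bounded combination of $\eta_0,\eta_1,\eta_2$, then
$\frac i2(\tau\wedge\alpha\wedge\bar\alpha)(\Xi)=\cos^2\varphi\,|\alpha(e_2)|^2+O(\varsigma|\alpha(e_2)|)$.
Since $\sin\varphi\,|\alpha(e_2)|\leq C\varsigma$, this gives
\begin{equation}
\label{Eq_Positive}
  |\alpha(e_2)|^2\leq i\,(\tau\wedge\alpha\wedge\bar\alpha)(\Xi)+C\varsigma^2 .
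\end{equation}
Taking $\alpha=\mu_1$ and $\alpha=\mu_2$ proves (1).

To prove (2), write $\Upsilon=\tau\wedge\Upsilon_2+\Upsilon_3$, where $\Upsilon_2$ and $\Upsilon_3$ do not involve $\tau$.
The form $\Upsilon_2$ is the sum of $O(|y|)\,\omega_1$ and terms containing some $\mu_j$ or $\bar\mu_j$.
Since $|\mu_j(e_2)|+|\mu_j(e_3)|\leq CQ^{1/2}$, the form $\tau\wedge\Upsilon_2$ satisfies the asserted bound.
Each monomial of $\Upsilon_3$ either contains $\eta_0$ or $\bar\eta_0$, or has coefficient $O(\eps)$.
In either case, one of its three factors can be taken to be bounded with respect to $g$.
According to whether this factor is evaluated on $\sin\varphi\,n$, on $e_2$, or on $e_3$, we obtain
\[
  |\Upsilon_3(\Xi)|\leq C\big(\sin\varphi\,|e_2||e_3|+\varsigma|e_3|+\varsigma|e_2|\big)\leq C\varsigma\cA^{1/2}.
\]

Finally, $\vol$ is the sum of a negligible form and a multiple of $\tau\wedge\omega_1$ by a positive function which is bounded above and below.
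This gives $|\vol(\Xi)|\leq C\cA$.
We have $\cA\leq C(|\eta_1(e_2)|^2+Q)$.
By \eqref{Eq_Positive} with $\alpha=\eta_1$ and by (2),
\[
  \cA\leq C\big(\vol(\Xi)+Q+Q^{1/2}\cA^{1/2}+|y|\cA\big).
\]
The last two terms can be absorbed, which proves (3).
\end{proof}

\begin{prop}
\label{Prop_NonConcentration}
There is a neighborhood $R_*$ of $R$ in $N$ with the following property.
If $\Gamma'$ is sufficiently close to $\Gamma$, and $T$ is an associative cycle supported sufficiently close to $\Gamma$, then
\[
  \int_{R_*}\mathrm{dist}(\cdot,\Gamma')^2\cA\,d\|T\|\leq\frac12\int\mathrm{dist}(\cdot,\Gamma')^2\cA\,d\|T\| .
\]
\end{prop}

\begin{proof}
Denote the last integral by $\mathcal N$.
In a ramified chart, $|y|$ is comparable to the distance to $\Gamma'$.
Let $\chi(t,\zeta)$ be the cut-off function of the chart.
All integrals are taken with respect to $\|T\|$.

\medskip\noindent\textbf{Step 1.} \emph{We have $\int\chi^2Q\leq C\mathcal N$.}

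Since $\mu_j$ vanishes on $T\Gamma'$, there is a function $y_j$, linear in $y$, such that $dy_j-\mu_j$ vanishes at $y=0$.
Let $\Theta$ be one of the $2$--forms $\eta_0\wedge\eta_1$, $\tau\wedge\bar\mu_1$, $\tau\wedge\bar\mu_2$.
Each of them vanishes on $T\Gamma'$, and restricts to $O(\eps)$ in $C^1$ on the fibers of $\pi$.
Therefore $d\Theta$, and the product of $\Theta$ with any bounded smooth $1$--form, are negligible.
It follows that
\[
  d(\chi^2y_j\Theta)-\chi^2\mu_j\wedge\Theta
\]
is a sum of terms of the form $\chi\cdot(\text{a component of }y)\cdot(\text{a negligible form})$.
Since $\del T=0$, Proposition~\ref{Prop_Planes}(2) gives
\[
  |T(\chi^2\mu_j\wedge\Theta)|\leq C\int\chi|y|\big(Q^{1/2}\cA^{1/2}+|y|\cA\big).
\]
Now $\Omega=\mu_2\wedge\eta_0\wedge\eta_1$ and $\tau\wedge\mu_j\wedge\bar\mu_j=-\mu_j\wedge\tau\wedge\bar\mu_j$.
By Proposition~\ref{Prop_Planes}(1), $\int\chi^2Q$ satisfies the same bound.
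The claim follows from the Cauchy--Schwarz inequality.

\medskip\noindent\textbf{Step 2.} \emph{Conclusion.}

Let $\delta>0$.
The set $R$ is compact, and by Proposition~\ref{Prop_R} it meets every $\zeta^1$--line in a finite set.
Hence there is a smooth function $\chi_\delta\colon B\to[0,1]$ which is equal to one near $R$ and has integral at most $\delta$ along every $\zeta^1$--line.
Integrating it in $\zeta^1$ gives a function $\xi$ with $|\xi|\leq\delta$ and $d\xi\wedge d\zeta^2\wedge dt=\chi_\delta\vol$.
The forms $dy\wedge d\zeta^2\wedge dt$ are negligible.
By Stokes' theorem, Proposition~\ref{Prop_Planes}, and Step~1,
\[
  T(\chi^2|y|^2\chi_\delta\vol)=-T\big(\xi\,d(\chi^2|y|^2)\wedge d\zeta^2\wedge dt\big)\leq C\delta\mathcal N .
\]
Proposition~\ref{Prop_Planes}(3) and Step~1 now give
\[
  \int\chi^2\chi_\delta|y|^2\cA\leq C\Big(\delta+\sup_{\operatorname{supp}T}|y|^2\Big)\mathcal N ,
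\]
with $C$ independent of $\delta$.
Choose $\delta$ small, and let $R_*$ be the union over the charts of the interiors of the sets $\{\chi=\chi_\delta=1\}$.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm_Kuranishi}(3)}

Suppose the assertion fails for every choice of $\cU$, $\eps_0$, and $\cV$.
Then there is a sequence $T_n$ as in Proposition~\ref{Prop_Allard} none of whose members belongs to the Kuranishi family.
The sections in $O$ are supported away from $R$, so $\kappa_n:=\pr\,\tilde u_n$ is defined and tends to zero.
Let $(u_n,o_n)$ be the small solution of \eqref{Eq_Kuranishi} for $(\bp_n,\eps_n,\kappa_n)$.
Denote the graph of $u_n$ by $\Gamma_n$, and set
\[
  v_n:=\tilde u_n-u_n\quad\text{and}\quad
  \mathcal N_n:=\int\mathrm{dist}(\cdot,\Gamma_n)^2\cA\,d\|T_n\| .
\]
We have $\mathcal N_n>0$.
Otherwise $T_n$ would be supported in $\Gamma_n$, and hence equal to it by the constancy theorem.

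Outside $R_*$, $T_n$ is a graph over part of a fixed compact set $\Gamma_\circ\subset\Gamma\setminus R$, and there $\cA\|T_n\|$ is comparable to $\vol_\Gamma$.
By Proposition~\ref{Prop_NonConcentration},
\[
  \mathcal N_n\leq C\|v_n\|_{L^2(\Gamma_\circ)}^2 .
\]
Conversely, Proposition~\ref{Prop_Planes}(3) shows that for every compact subset of $\Gamma\setminus R$ and all large $n$, the integral of $|v_n|^2$ over this subset is at most $C\mathcal N_n$.
Here $C$ does not depend on the subset.

Divide $(v_n,o_n)$ by $\|v_n\|_{L^2(\Gamma_\circ)}+|o_n|>0$.
We have $\cF(\tilde u_n)-\cF(u_n)=o_n$.
This is a linear elliptic equation for $v_n$, whose coefficients converge to those of $L_0$ in $C^\infty_{\mathrm{loc}}(\Gamma\setminus R)$.
Hence a subsequence converges in $C^\infty_{\mathrm{loc}}(\Gamma\setminus R)$ to a pair $(v,o)\neq0$ with
\[
  v\in L^2(\Gamma),\qquad L_0v=o\ \text{ on }\Gamma\setminus R,\qquad\pr\,v=0 .
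\]
A smooth curve in a $3$--manifold has capacity zero.
By Proposition~\ref{Prop_R}(2), so does the compact set $R$.
That is, there are functions equal to one near $R$ with arbitrarily small $H^1$ norm.
Using them to cut off test sections shows that $L_0v=o$ holds on $\Gamma$ in the sense of distributions.
Thus $\bar L_0(v,-o)=0$, contradicting Proposition~\ref{Prop_Invertible}(1).
The uniqueness of $\kappa$ is clear from \eqref{Eq_Kuranishi}. \qed

\section{Proof of Theorem~\ref{Thm_WallCrossing}}

In this situation $\dim O=1$.
Write $\ob(\lambda,\eps,\kappa)$ for $\ob(\bp_\lambda,\eps,\kappa)$.
By \eqref{Eq_dob}, $\del_\lambda\ob\neq0$ at the origin.
Hence the zeros of $\ob$ with $\kappa=0$ form a smooth curve $\lambda=\lambda(\eps)$.
Set $\Gamma_\eps:=\Gamma(\bp_{\lambda(\eps)},\eps,0)$.

If $\Gamma'$ is critical for $\psi_{\bp,\eps}$, then $c\Gamma'$ is critical for $\psi_{\bp,\eps/c}$, and both describe the same associative.
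By Theorem~\ref{Thm_Kuranishi}(2), this defines a local action of $\R^+$ on $\ob^{-1}(0)$.
Its generator has components $(0,-\eps,\kappa')$, where $\kappa'$ is close to $\pr\,\hat v\neq0$.
Therefore, every zero of $\ob$ near the origin can be rescaled so that $\kappa=0$.
Together with Theorem~\ref{Thm_Kuranishi}(3), this proves (2).

Along the curve we have
\[
  \del_\kappa\ob\cdot\kappa'=\eps\,\del_\eps\ob=-\eps\lambda'(\eps)\,\del_\lambda\ob .
\]
For $\eps>0$, the deformation operator of $\tilde P_\eps$ is thus invertible if and only if $\lambda'(\eps)\neq0$.
This proves (1).

Since $\psi_{\bp,-\eps}=s_{-1}^*\psi_{\bp,\eps}$, the form $\del_\eps\psi_{\bp,\eps}|_{\eps=0}$ is odd under $s_{-1}$.
If $\Gamma=-\Gamma$, then $s_{-1}$ preserves $\hat v$ and the orientation of $\Gamma$.
By \eqref{Eq_dob}, $\del_\eps\ob=0$ at the origin, which proves (3). \qed

\section{Proof of Theorem~\ref{Thm_Z2}}

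\subsection{Perturbations}

Given a self-adjoint endomorphism $M$ of $N$ and $c\in\R$, consider
\begin{equation}
\label{Eq_Perturbation}
  \psi_\bp+d\Big(\chi(|x|/r)\,\big(\tfrac12\langle Mx,x\rangle+c|x|^4\big)\,\pi^*\vol_P\Big),
\end{equation}
where $x\in N$ and $\chi$ is a cut-off function equal to one near zero.
This form agrees with $\psi_\bp$ along $P$, and differs from it by $O(r)$ in $C^0$.
It defines an element of $\cP$ if $r$ is small, or if $M$ and $c$ are small.
The perturbation changes $D_\bp$ to $D_\bp+M$.

The second term changes $\psi_{\bp,\eps}$ by $c\,\eps^2d(|x|^4\pi^*\vol_P)$.
Suppose that $\Gamma=-\Gamma$ is a transverse crossing.
Differentiating \eqref{Eq_Kuranishi} twice in $\eps$ shows that this term changes $\langle\del_\eps^2\ob,\hat v\rangle$ at the origin by $-8c\int_\Gamma|x|^4\pi^*\vol_P$.
Since $\lambda''(0)=-\del_\eps^2\ob/\del_\lambda\ob$, the crossing is simple for all but one value of $c$.

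Away from $R$, we represent normal vector fields along a Fueter submanifold by vertical vector fields.
These are sections of $\pi^*N$.
Under this identification $L_0$ corresponds to $D_\bp$, and $\hat v$ corresponds to the tautological section.

\subsection{Generic paths}

Let $\Gamma$ be the graph of a non-degenerate harmonic $\Z_2$ spinor $\Psi$, and suppose that $P$ is unobstructed.
We claim that every element of $K$ is invariant under $s_{-1}$.
Suppose $v\in K$ is anti-invariant, and represent it by a smooth anti-invariant vector field along $\Gamma$.
The projection of this vector field to $P$ vanishes on $R$, so it is $O(r^{1/2})$, whereas $\nabla\Psi=O(r^{-1/2})$.
Hence the vertical representative of $v$ is bounded.
It descends to a bounded solution of $D_\bp v=0$ on $P\setminus Z$.
This extends over $Z$, and so vanishes.

Choose the function $\chi$ in the definition of $O$ to be invariant.
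By uniqueness, all the Fueter submanifolds in the Kuranishi model are then invariant.
If $v\in K$ satisfies $\int\langle M\Psi,v\rangle=0$ for all self-adjoint $M$, then the symmetric product of $\Psi$ and $v$ vanishes, so $v=0$.
By \eqref{Eq_dob}, after shrinking the model, the derivative of $\ob(\cdot,0,\cdot)$ in the direction of a fixed finite-dimensional space of perturbations \eqref{Eq_Perturbation} is surjective.

The space of pairs $(\bp,\Gamma)$ is second countable.
Hence the pairs under consideration are covered by countably many such models, and in fact by the smaller domains $\cU'\times\cI'$ with $\cU'\subset\cU$ closed and $\cI'\subset\cI$ compact.
Fix one of these.
By Sard's theorem, for an open and dense set of paths the map $(\lambda,\kappa)\mapsto\ob(\bp_\lambda,0,\kappa)$ is transverse to zero on the smaller domain.
At a zero, the kernel of its derivative is then one-dimensional, and is spanned by the generator of dilations.
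It follows that $\ker L=\R\hat v$.
It also follows that $\del_\lambda\cF$ is not in the image of $L$, which is the orthogonal complement of $\hat v$ by Proposition~\ref{Prop_Invertible}(1).
Thus every zero is a transverse crossing, and up to dilation there are finitely many.
For an open and dense set of paths they are all simple, by varying $c$.
Intersecting over all the models proves (1).

\subsection{Existence}

The cover $\tilde P\to P$ determines a link $Z$ and a line bundle $\mathfrak l$ as in Definition~\ref{Def_Z2}.

\medskip\noindent\textbf{Step 1.} \emph{There is an $M$ for which $D_\bp+M$ has a non-degenerate harmonic $\Z_2$ spinor with data $(Z,\mathfrak l)$.}

Expand $D_\bp$ according to homogeneity in the directions normal to $Z$.
The leading term is the constant coefficient Dirac operator $D_\perp$ of the normal planes.
Its solutions of degree $1/2$ form a real vector bundle of rank four over $Z$.
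Choose a nowhere vanishing section $\Psi_0$ of this bundle.
In polar coordinates, $D_\perp$ is an invertible factor times $r^{-1}(r\del_r-A)$, with $A$ self-adjoint and elliptic on the circle.
It therefore maps the polynomials in $\log r$ with coefficients homogeneous of degree $j$ onto those with coefficients of degree $j-1$.
Solving order by order and applying Borel's lemma gives $\Psi=\Psi_0+\Psi_1$ near $Z$, as in Definition~\ref{Def_Z2}, such that $\Psi':=D_\bp\Psi$ vanishes to infinite order along $Z$.
Since $N\otimes\mathfrak l$ has rank four, $\Psi$ extends to a nowhere vanishing section over $P\setminus Z$.
The endomorphism
\[
  M:=-\frac{\Psi'\Psi^*+\Psi\Psi'^*}{|\Psi|^2}+\frac{\langle\Psi',\Psi\rangle\,\Psi\Psi^*}{|\Psi|^4}
\]
is self-adjoint, extends smoothly over $Z$, and satisfies $(D_\bp+M)\Psi=0$.
By Proposition~\ref{Prop_Z2Graph}, the graph of $\pm\Psi$ is a Fueter submanifold $\Gamma\cong\tilde P$.

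\medskip\noindent\textbf{Step 2.} \emph{We can arrange that $K=\R\hat v$ and that $P$ is unobstructed.}

Let $M'$ be the projection onto $\Psi^\perp$, multiplied by a non-negative bump function supported in a ball in $P\setminus Z$.
Then $\Gamma$ remains a Fueter submanifold for $M+aM'$, and $L_0$ changes to $L_0+aM'$.

If $v\in K$ and $M'v=0$, then $v=f\Psi$ on an open subset of $\Gamma\setminus R$.
The Dirac equation forces $f$ to be locally constant.
Since $\Gamma\setminus R$ is connected, unique continuation gives $v\in\R\hat v$.

Suppose there are $a_n\to0$, with $a_n\neq0$, and $v_n\in\ker(L_0+a_nM')$ of unit $L^2$ norm and orthogonal to $\hat v$.
By Proposition~\ref{Prop_APriori}, a subsequence converges to a non-zero $v\in K$ orthogonal to $\hat v$.
Pairing the equation for $v_n$ with $v$ gives $\int\langle M'v_n,v\rangle=0$.
In the limit, $M'v=0$, which is a contradiction.
Thus $K=\R\hat v$ after replacing $M$ by $M+aM'$ for a small $a\neq0$.

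A harmonic spinor on $P$ defines an anti-invariant element of $K$.
Hence $P$ is unobstructed as well.

\medskip\noindent\textbf{Step 3.} \emph{Conclusion.}

Define a path by \eqref{Eq_Perturbation} with $M+\lambda\,\mathrm{id}$ in place of $M$, for small $|\lambda|$.
The derivative in the definition of a transverse crossing is $\int_\Gamma|x|^2\pi^*\vol_P>0$.
Choose $c$ so that the crossing is simple, and then choose $r$ as small as required.

A nearby path of coclosed $G_2$--structures can be moved into $\cP$, because $P$ is unobstructed.
For this path, $\lambda\mapsto\ob(\bp_\lambda,0,0)$ still has a transverse zero, at which $\del_\eps^2\ob\neq0$ by continuity.
As in the previous subsection, the corresponding Fueter submanifold is an invariant transverse crossing.
By Theorem~\ref{Thm_WallCrossing}(3), it is simple.
This proves (2). \qed

\appendix
\section{Proof of Proposition~\ref{Prop_Z2Graph}}
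\label{Sec_Graph}

Let $(t,z)\in\R\times\C$ be normal coordinates along $Z$, and let $(t,\tilde\zeta)$ with $\tilde\zeta^2=z$ be coordinates on the branched cover.
The leading term $\Psi_0$ solves the Dirac equation in the normal planes.
In a suitable frame it is therefore of the form $(a(t)\tilde\zeta,\ b(t)\overline{\tilde\zeta})$ with $(a,b)\neq0$.
This is an injective real linear function of $\tilde\zeta$.

Call a function \emph{regular} if it is the sum of a polynomial in $\tilde\zeta$, with coefficients smooth in $t$, and a remainder which is $O(|\tilde\zeta|^{2+\delta})$, for some $\delta>0$, together with all its iterated derivatives by vector fields tangent to $\{\tilde\zeta=0\}$.
Regular functions are $C^2$, and so are all their $t$--derivatives.
By Definition~\ref{Def_Z2}, $\Psi$ is regular.
Hence $(t,\tilde\zeta)\mapsto(t,\tilde\zeta^2,\Psi)$ is a $C^2$ immersion.
It is injective because $\Psi$ vanishes only on $Z$.
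Its image $\Gamma$ is critical away from $Z$, and thus everywhere.
The projection $\pi|_\Gamma$ has finite fibers and nowhere vanishing derivative.

It remains to show that $\Gamma$ is smooth along $Z$.
Choose a ramified chart with linear fiber coordinates.
The change of variables $\tilde\zeta\mapsto\zeta$ is regular and preserves the axis $\{\tilde\zeta=0\}$.
The same is true of its inverse, so the function $U(t,\zeta)$ is regular.
In particular, $\del_t^jU$ is $C^{1,\alpha}$ in $\zeta$ for every $j$.

The equation for $U$ is a smooth relation among $t$, $\zeta$, $U$, $\nabla_\zeta U$, and $\del_tU$.
By the discussion following \eqref{Eq_sigma0}, it is elliptic on each slice if $\del_tU$ is regarded as given.
Suppose that all $\del_t^jU$ are $C^{m,\alpha}$ in $\zeta$, locally uniformly in $t$.
Schauder estimates on the slices show that $U$ is $C^{m+1,\alpha}$ in $\zeta$.
Differentiating the equation in $t$ gives the same for $\del_t^jU$, by induction on $j$.
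By induction on $m$, $U$ is smooth. \qed

\end{document}
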